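\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theo}[lemma]{Theorem}
\newtheorem{coro}[lemma]{Corollary}
\newtheorem{rem}[lemma]{Remark}

\DeclareMathOperator{\divv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\jump}[1]{[\![#1]\!]}
\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[Contact problems with large Coulomb friction]{Existence and interface regularity in three-dimensional contact problems with arbitrarily large Coulomb friction}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the static contact of a three-dimensional linearly elastic body with a rigid obstacle, or with a second elastic body, under Signorini's conditions and Coulomb's law of friction. Neither law is regularised. For materials that are isotropic at the contact surface, we prove that a solution exists for every bounded continuous friction coefficient. To our knowledge, existence was known only for small coefficients or in two dimensions. The proof rests on a local $L^2$ estimate for the contact traction. It is obtained by reducing the problem to the interface and splitting the gradient of the slip along and across the slip direction.
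\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

This paper is about the solvability of the contact problem
\begin{align}
\label{P1} -\divv \sigma(u) = f \quad &\text{ in } \Omega \, ,\\
\label{P2} \gamma \geq 0, \quad p \geq 0, \quad p\,\gamma = 0 \quad &\text{ on } S \, ,\\
\label{P3} |q| \leq \F \, p, \quad q \cdot s = - \F \, p \, |s| \quad &\text{ on } S \, .
\end{align}
The set $\Omega \subset \R^3$ is either one elastic body $\Omega_1$, which may touch a rigid obstacle along a part $S$ of its boundary, or the union of two bodies $\Omega_1$ and $\Omega_2$ with interface $S$. The displacement is $u$, its restriction to $\Omega_i$ is $u_i$, and the stress is $\sigma(u) = \mathbb{C}\, e(u)$, where $e(u)$ is the symmetric gradient. Each body is clamped on a part of its remaining boundary and loaded on the rest.

Let $\nu$ be the unit normal on $S$ pointing out of $\Omega_1$. We write $\jump{u} = u_1 - u_2$, with $u_2 := 0$ for a rigid obstacle. The traction $t = \sigma(u)\nu$ is the same on both sides of an interface. The \emph{pressure} $p$, the \emph{friction force} $q$, the \emph{gap} $\gamma$ and the \emph{slip} $s$ are defined by
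\begin{align}\label{defs}
t = - p \, \nu + q, \quad q\cdot\nu = 0, \qquad \gamma(u) = g - \jump{u}\cdot \nu, \qquad s(u) = \jump{u-u^0}_{\rm tan} \, .
\end{align}
Here the subscript denotes the tangential part, $g$ is the initial gap, and $u^0$ is a given displacement from which the slip is measured. The classical static problem has $u^0 = 0$. In a time-stepping scheme, $u^0$ is the previous state. The function $\F \geq 0$ is the friction coefficient. We want to solve \eqref{P1}--\eqref{P3} with no restriction on its size.\\

{\bf Earlier work and the contribution of this paper:} The frictionless problem is a convex minimisation problem, solved by Fichera \cite{Fichera}. The problem with Coulomb friction was formulated by Duvaut and Lions \cite{DL}, who left existence open. The difficulty is one of compactness. The energy bounds $p$ in $H^{-1/2}$ and $|s|$ in $H^{1/2}$, and this does not allow one to pass to the limit in their product. The difficulty disappears if the pressure in \eqref{P3} is mollified \cite{Duvaut}, if \eqref{P2} is replaced by a compliance law \cite{KMS}, or if the problem is discretised \cite{Haslinger}.

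For the unmodified problem, the first existence theorem is due to Ne\v{c}as, Jaru\v{s}ek and Haslinger \cite{NJH}, who treated a strip. They gained a fraction of a derivative by tangential translations and applied a fixed point theorem to the friction threshold. The method was extended to general bodies and refined in \cite{Jarusek}, \cite{Kato}, \cite{EJ}; see the monograph \cite{EJK}, and \cite{Andersson} for quasistatic evolutions. In all these works the friction term is absorbed by the elastic energy. For this reason $\F$ has to stay below a threshold that depends on the material. The results for bounded bodies also commonly require $\F$ to vanish near the rim of $S$.

The closest earlier result is that of Ballard and Iurlano \cite{BI}. Using pseudomonotone operators, they proved existence for arbitrarily large friction coefficients in \emph{two-dimensional} isotropic elasticity. They also showed that existence can fail for large friction if the material is anisotropic. Their argument needs a fine property of the Neumann-to-Dirichlet map, which they establish in the plane only. As far as we know, the three-dimensional problem with large friction has remained open, even for a smooth homogeneous isotropic body. We solve it here.

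Our strategy resembles that of the paper \cite{BDH} of Bothe, Druet and Haller on scalar transmission problems near a cusp. These authors split the derivatives of the solution by means of a unit vector field tangent to the interface, whose singularity they compensate with a vanishing weight. They first estimate one distinguished scalar quantity, and then use it as a datum in an elliptic problem of one dimension less. None of their theorems is needed below, but the scheme has a parallel here. Our lower-dimensional problem is a system on $S$ (Section \ref{reduction}). The scalar that can be estimated first is the gap. The tangent field is the slip direction $\tau = s/|s|$, which is singular where the bodies stick, and the weight is $|s|$. The new point is that both $\nabla\gamma$ and $|s|\,\nabla\tau$ obey $L^2$ estimates in which the friction force does not appear at all (Lemmas \ref{gaplemma} and \ref{turning}). The derivative of $|s|$ along $\tau$ then enters with a favourable sign, so that a large coefficient helps.

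Several tools are classical. The tangential translations in Lemma \ref{onebody}, and the use of problems with prescribed threshold in Section \ref{tresca}, go back to \cite{NJH}, \cite{Jarusek}. For the frictionless problem, a reduction to a scalar operator on the boundary was used by Schumann \cite{Schumann}. Lemma \ref{kato} is an inequality of Kato type, compare \cite{CC}. The continuation argument of Section \ref{continuation} adapts the notion of a stably solvable map from \cite{FMV}. We include proofs of all of these.\\

{\bf Setting and assumptions:} The index $i$ runs over $\{1\}$ or $\{1,2\}$, according to the number of bodies. We refer to the following conditions together as (A).
\begin{enumerate}
\item[(A1)] The $\Omega_i \subset \R^3$ are disjoint bounded Lipschitz domains, and $S$ is a relatively open subset of each $\partial\Omega_i$. Near each of its points, and in suitable Cartesian coordinates, $S$ is the graph of a $C^{1,1}$ function with $\Omega_1$ below it and $\Omega_2$, if present, above it. The rim $\Sigma := \overline{S}\setminus S$ has finite one-dimensional Hausdorff measure. The clamped parts $\Gamma_i \subset \partial\Omega_i\setminus S$ have positive area.
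\item[(A2)] The tensor $\mathbb{C}$ is bounded and measurable, has the usual symmetries, and is uniformly positive definite on symmetric matrices. Near each point of $S$ its restriction to $\Omega_i$ is Lipschitz continuous. Its boundary values on $S$ are isotropic, $\mathbb{C}\,e = 2\mu_i\, e + \lambda_i \,({\rm tr}\, e)\, I$.
\item[(A3)] The load is $\ell(\phi) = \int_\Omega f\cdot\phi\,dx + \sum_i \int_{\partial\Omega_i\setminus S} f_i\cdot\phi_i\,da$, with square integrable $f$ and $f_i$. Moreover $g \in H^1_{\rm loc}(S)$, $u^0 \in H^1(\Omega;\R^3)$, $\jump{u^0} \in H^1_{\rm loc}(S;\R^3)$ and $\gamma(u^0) \geq 0$.
\item[(A4)] The function $\F : S \to [0,\infty[$ is bounded and continuous.
\end{enumerate}
For example, $S$ may be a union of open faces of a Lipschitz polyhedron, and $\F$ may be any non-negative constant. By (A2) we have $\mu_i > 0$ and $3\lambda_i + 2\mu_i > 0$, and therefore
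\begin{align}\label{kappa}
1 < \kappa_i := \frac{\lambda_i + 3\mu_i}{\lambda_i+\mu_i} < 7 \, .
\end{align}

Let $V$ be the space of all $\phi \in H^1(\Omega;\R^3)$ with $\phi_i = 0$ on $\Gamma_i$. By Korn's inequality, the form $\E(u,\phi) := \int_\Omega \mathbb{C}\,e(u) : e(\phi)\,dx$ is coercive on $V$. Let $V_0$ consist of the elements of $V$ that vanish near $\Sigma$. This subspace is dense in $V$ (Appendix, Lemma \ref{rim}). We call a pair $u \in u^0 + V$, $t \in L^2_{\rm loc}(S;\R^3)$ \emph{balanced} if
\begin{align}\label{weak}
\E(u,\phi) = \ell(\phi) + \int_S t\cdot\jump{\phi}\,da \quad \text{ for all } \phi \in V_0 \, .
\end{align}
The traction $t$ is then determined by $u$. Given $0 \leq G \in L^2_{\rm loc}(S)$, an \emph{equilibrium with threshold $G$} is a balanced pair which satisfies, almost everywhere on $S$, the conditions \eqref{P2} and
\begin{align}\label{threshold}
|q| \leq G, \qquad q\cdot s = - G\,|s| \, .
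\end{align}
A \emph{solution} of \eqref{P1}--\eqref{P3} is an equilibrium with threshold $G = \F\,p$.\\

{\bf Main results:} The first theorem answers the existence question.

\begin{theo}\label{main}
Under the assumptions (A), the problem \eqref{P1}--\eqref{P3} has a solution $(u,t)$. It satisfies $t \in L^2_{\rm loc}(S;\R^3)$ and $u_i|_S \in H^1_{\rm loc}(S;\R^3)$.
\end{theo}

It is deduced from the following a priori estimate. The additional term $h$ in the threshold is what makes the continuation argument possible.

\begin{theo}\label{main2}
Assume (A). For every $x^0 \in S$ there are neighbourhoods $S' \subset S'' \subset\!\subset S$ of $x^0$ in $S$ and a constant $C$ with the following property. Let $(u,t)$ be an equilibrium whose threshold has the form $G = \vartheta\,\F\,p + h$ on $S''$, where $0 \leq \vartheta\leq 1$ and $h \in L^2(S'')$. Then
\begin{align*}
\|t\|_{L^2(S')} + \sum_i \|u_i\|_{H^1(S')} \leq C\,\big(1 + \|u\|_{H^1(\Omega)} + \|h\|_{L^2(S'')}\big) \, .
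\end{align*}
\end{theo}

In the setting that is usual in the literature, our solutions also solve the quasi-variational inequality of Duvaut and Lions. We put $\mathcal{K} := \{w \in u^0+V \, : \, \gamma(w) \geq 0\}$.

\begin{coro}\label{QVI}
Assume (A), and let $\nu$ be the restriction to $S$ of a Lipschitz field on $\R^3$. Then every solution satisfies $|t|\,|\phi_i| \in L^1(S)$ and \eqref{weak} for all $\phi\in V$. Moreover $u \in \mathcal{K}$ and
\begin{align*}
\E(u,w-u) + \int_S \F\,p\,\big(|s(w)| - |s(u)|\big)\,da \geq \ell(w-u) \quad \text{ for all } w \in \mathcal{K} \, .
\end{align*}
\end{coro}

\begin{rem}
The solution $u$ has all the properties required of $u^0$ in (A3). Hence every step of the implicit time discretisation of the quasistatic problem with varying loads is solvable. We make no claim about the limit of vanishing time step.
\end{rem}

\begin{rem}
In view of the two-dimensional examples in \cite{Hild} and \cite{BI}, one should expect neither uniqueness nor an extension to all anisotropic materials. We do not treat discontinuous friction coefficients, which are allowed in \cite{EJK} under a smallness condition.
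\end{rem}

\section{Reduction to the interface}\label{reduction}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(\R^2)$. Let $\Lambda = (-\Delta)^{1/2}$ and $R = \nabla\Lambda^{-1}$ be the Fourier multipliers on $\R^2$ with symbols $|\xi|$ and ${\rm i}\,\xi/|\xi|$. For a scalar $w$ and a planar vector field $z$, in $L^2$ or $H^1$ as appropriate, we have
\begin{gather}\label{rules}
\begin{gathered}
\|\Lambda w\| = \|\nabla w\|, \quad \|Rw\| = \|w\|, \quad \|R\cdot z\| \leq \|z\|, \quad \langle R\cdot z, \Lambda w\rangle = -\langle z,\nabla w\rangle \, ,\\
R\cdot\Lambda z = \divv z, \qquad R\cdot Rw = -w, \qquad R\cdot\nabla w = -\Lambda w \, .
\end{gathered}
\end{gather}
For real numbers $a$ and $b$, we define an operator on $\R^3$-valued functions $(z,w)$ by
\begin{align}\label{Nab}
\N_{a,b}(z,w) := \big(\Lambda z - (a-1)\,R\divv z + b\,\nabla w, \ \ a\,\Lambda w - b\,\divv z\big) \, .
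\end{align}
Its symbol is Hermitian. With $\hat\xi = \xi/|\xi|$, the eigenvectors of the symbol are $(\hat\xi^\perp,0)$, $(\hat\xi,-{\rm i})$ and $(\hat\xi,{\rm i})$, whatever the values of $a$ and $b$. The corresponding eigenvalues are
\begin{align}\label{eigen}
|\xi|, \qquad (a+b)\,|\xi|, \qquad (a-b)\,|\xi| \, .
\end{align}

Throughout this section we fix $x^0 \in S$, and $\mu_i$, $\lambda_i$, $\kappa_i$ denote the values at $x^0$. The operators
\begin{align}\label{Ni}
\N_1 := \mu_1\,\N_{1+1/\kappa_1,\ 1-1/\kappa_1}, \qquad \N_2 := \mu_2\,\N_{1+1/\kappa_2,\ 1/\kappa_2-1}
\end{align}
map boundary displacement to boundary traction for the Lam\'e systems in the half-spaces $H_1 = \{y_3<0\}$ and $H_2 = \{y_3>0\}$. This is recalled in the Appendix, Lemma \ref{halfspace}.

We choose coordinates with $x^0 = 0$ and $\nu(0) = (0,0,1)$. Near the origin, $S$ is the graph of a $C^{1,1}$ function $\psi$ with $\nabla\psi(0) = 0$. From now on we use the variables $y = (x_1,x_2,x_3-\psi(x_1,x_2))$, in which $\Omega_i$ coincides locally with $H_i$, and $S$ with $\R^2$. For small $\rho>0$ we fix $\zeta\in C_c^\infty(B_\rho)$ with $0\leq\zeta\leq1$ and $\zeta = 1$ on $B_{\rho/2}$. Given a balanced pair, we set
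\begin{align*}
U_i := \zeta\,u_i \ \text{ on } H_i, \qquad T := \zeta\,t \ \text{ on } \R^2, \qquad E := 1+\|u\|_{H^1(\Omega)} \, ,
\end{align*}
and we denote the trace of $U_i$ by $\bar U_i$. Constants never depend on the pair. They depend on $\rho$ only if this is indicated.

\begin{lemma}\label{onebody}
For all sufficiently small $\rho$ and every balanced pair, $\bar U_i$ belongs to $H^1(\R^2;\R^3)$ and
\begin{align}\label{onebodyest}
\|\nabla\bar U_i\| \leq C\,\|T\| + C_\rho\,E, \qquad \|\N_i\bar U_i + (-1)^i\,T\| \leq C\,\rho\,\|T\| + C_\rho\,E \, .
\end{align}
\end{lemma}

\begin{proof}
We treat $i=1$ and drop the index on $U$ and $H$. The case $i = 2$ differs only in the sign of $t$. In the variables $y$, the elastic form has a Lipschitz coefficient tensor $A$, and $A_0 := A(0)$ is the Lam\'e tensor. Cutting off $A - A_0$ outside $B_\rho$, we may assume that $|A-A_0|\leq C\rho$ and $|\nabla A|\leq C$ on all of $H$.

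For $\Phi\in H^1(H;\R^3)$, we test \eqref{weak} with $\zeta\,\Phi$ on $\Omega_1$, and with zero on $\Omega_2$. We use
\begin{align*}
A\nabla U:\nabla\Phi = A\nabla u:\nabla(\zeta\Phi) - A\nabla u:(\Phi\otimes\nabla\zeta) + A(u\otimes\nabla\zeta):\nabla\Phi
\end{align*}
and integrate the last term by parts, which is possible since $A(u\otimes\nabla\zeta)\in H^1$. The area element of $S$ is $1+O(\rho)$ on the support of $\zeta$. The result is
\begin{align}\label{flatweak}
\int_H A\nabla U:\nabla\Phi\,dy = \int_H F\cdot\Phi\,dy + \langle T',\bar\Phi\rangle \, ,
\end{align}
where $F$ is supported in $B_\rho$, $\|F\|_{L^2(H)}\leq C_\rho E$ and $\|T'-T\|\leq C\rho\,\|T\| + C_\rho E$.

For $z\in\R^2$, let $\delta_zW(y) := W(y+(z,0)) - W(y)$. We choose $\Phi = \delta_{-z}\delta_zU$ in \eqref{flatweak}. By Korn's inequality in the half-space, $\int_H A\nabla W:\nabla W\,dy \geq C^{-1}\|\nabla W\|^2_{L^2(H)}$ for all $W \in H^1(H;\R^3)$, provided that $\rho$ is small. Moreover $|\delta_zA|\leq C|z|$ and $\|\Phi\|_{L^2(H)}\leq|z|\,\|\delta_z\nabla U\|_{L^2(H)}$. Young's inequality therefore gives
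\begin{align}\label{shift}
\|\delta_z\nabla U\|^2_{L^2(H)} \leq C_\rho\,|z|^2E^2 + C\,\langle T',\delta_{-z}\delta_z\bar U\rangle \, .
\end{align}
With a hat denoting the Fourier transform in $(y_1,y_2)$, we put
\begin{align*}
m_\epsilon(\xi) := \int_{\epsilon<|z|<1}\frac{|e^{{\rm i} z\cdot\xi}-1|^2}{|z|^3}\,dz, \qquad I_\epsilon := \int_{-\infty}^0\int_{\R^2}m_\epsilon\,|\widehat{\nabla U}|^2\,d\xi\,dy_3 < \infty \, .
\end{align*}
We have $m_\epsilon\leq C|\xi|$, and $m_\epsilon$ increases as $\epsilon\to0$ to a function bounded below by $C^{-1}|\xi|-C$. We also have the trace inequality
\begin{align}\label{trace}
|\xi|\,|\hat U(\xi,0)|^2\leq\int_{-\infty}^0|\widehat{\nabla U}(\xi,y_3)|^2\,dy_3 \, .
\end{align}
Integrating \eqref{shift} against $|z|^{-3}dz$ over $\epsilon<|z|<1$, we find
\begin{align*}
I_\epsilon\leq C_\rho E^2 + C\,\|T'\|\,\Big(\int_{\R^2}m_\epsilon^2\,|\hat U(\xi,0)|^2\,d\xi\Big)^{1/2}\leq C_\rho E^2 + C\,\|T'\|\,I_\epsilon^{1/2} \, .
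\end{align*}
We let $\epsilon\to0$ and use \eqref{trace} once more. This proves
\begin{align}\label{half}
\|\nabla\bar U\|\leq\|\Lambda^{1/2}\nabla U\|_{L^2(H)}\leq C\,\|T\| + C_\rho E \, ,
\end{align}
which contains the first claim.

Next let $\varphi$ be a Schwartz field on $\R^2$ whose Fourier transform vanishes near zero, and let $\Phi$ be its extension from Lemma \ref{halfspace}. Green's formula gives $\int_HA_0\nabla U:\nabla\Phi\,dy = \langle\bar U,\N_1\varphi\rangle = \langle\N_1\bar U,\varphi\rangle$. Thus \eqref{flatweak} and \eqref{extension} yield
\begin{align*}
|\langle\N_1\bar U - T',\varphi\rangle| &= \Big|\int_H F\cdot\Phi - (A-A_0)\nabla U:\nabla\Phi\,dy\Big|\\
&\leq C\,\Big(\|F\|_{L^2(H)} + \big\|\Lambda^{1/2}\big((A-A_0)\nabla U\big)\big\|_{L^2(H)}\Big)\,\|\varphi\| \, .
\end{align*}
Up to a constant factor, $\|\Lambda^{1/2}W\|_{L^2(H)}^2$ equals $\int_{\R^2}\|\delta_zW\|_{L^2(H)}^2|z|^{-3}dz$. Since $|\delta_zA|\leq C\min\{|z|,1\}$, the last norm in the display is at most $C\rho\,\|\Lambda^{1/2}\nabla U\|_{L^2(H)} + C\,\|\nabla U\|_{L^2(H)}$. The fields $\varphi$ are dense in $L^2$, so the second claim follows from \eqref{half}.
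\end{proof}

We now combine the two bodies. Define $m>0$ by $1/m = \sum_i1/\mu_i$ and put $\theta_i := m/\mu_i$, with $\theta_2 := 0$ for a rigid obstacle. Then $\theta_1+\theta_2 = 1$ and $\theta_1>0$. We determine $a$ and $b$ from
\begin{align}\label{ab}
a+b = \frac{2}{\theta_1+\kappa_2\,\theta_2}, \qquad a-b = \frac{2}{\kappa_1\,\theta_1+\theta_2} \, .
\end{align}
By \eqref{kappa}, the first denominator is at least $1$, the second is larger than $1$, and their sum is smaller than $8$. Since $a$ is the sum of their reciprocals, we obtain
\begin{align}\label{range}
\tfrac12<a<2, \qquad |b|<a \, .
\end{align}
Let $O$ be a Lipschitz field of rotations on $S$ near the origin, with $O\nu = (0,0,1)$ and $O(0) = I$. It maps tangent vectors to $\R^2\times\{0\}$, which we identify with $\R^2$. We define functions on $\R^2$ by
\begin{align}\label{tilde}
\tilde s := m\,\zeta\,Os, \qquad \tilde\gamma := m\,\zeta\,\gamma, \qquad \tilde q := \zeta\,Oq, \qquad \tilde p := \zeta\,p \, .
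\end{align}

\begin{prop}\label{planar}
For all sufficiently small $\rho$ and every balanced pair, $\tilde s$ and $\tilde\gamma$ belong to $H^1(\R^2)$, and
\begin{align*}
\tilde q = \Lambda\tilde s - (a-1)\,R\divv\tilde s - b\,\nabla\tilde\gamma + F_1, \qquad \tilde p = a\,\Lambda\tilde\gamma + b\,\divv\tilde s + F_2 \, ,
\end{align*}
where $\|F_1\|+\|F_2\|\leq C_0\,\rho\,(\|\tilde p\|+\|\tilde q\|) + C_\rho\,E$ with $C_0$ independent of $\rho$.
\end{prop}

\begin{proof}
Put $\N := m\,\N_{a,b}$. By \eqref{eigen}, \eqref{Ni} and \eqref{ab}, the symbols satisfy $\N^{-1} = \sum_i\N_i^{-1}$. The multipliers $\N\N_i^{-1}$ are bounded on $L^2$, and their sum is the identity. For $\bar U := \zeta\jump{u}$ we thus have
\begin{align*}
\N\bar U - T = \sum_i(-1)^{i+1}\,\N\N_i^{-1}\big(\N_i\bar U_i + (-1)^iT\big) \, .
\end{align*}
Moreover, $\|OT-T\|\leq C\rho\,\|T\|$ and $\|\nabla(O\bar U-\bar U)\|\leq C\rho\,\|\nabla\bar U\| + C\,\|\bar U\|$. Lemma \ref{onebody} now shows that $\|\N(O\bar U) - OT\|\leq C\rho\,\|T\| + C_\rho E$. Finally,
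\begin{align*}
OT = (\tilde q,-\tilde p), \qquad m\,O\bar U = (\tilde s,-\tilde\gamma) + m\,\zeta\,\big(O\jump{u^0}_{\rm tan},\,g\big) \, ,
\end{align*}
and the last term is a fixed element of $H^1(\R^2;\R^3)$ by (A3).
\end{proof}

\section{Directional estimates}\label{direction}

In this section we study the planar system by itself. We fix $a$ and $b$ subject to \eqref{range} and put $c := a-1$. Since $-\frac12<c<1$, we have
\begin{align}\label{margin}
a+1-3\,|c| = 2+c-3\,|c|>0 \, .
\end{align}
We consider $s\in H^1(\R^2;\R^2)$, $\gamma\in H^1(\R^2)$ and square integrable $q$, $p$, $F_1$, $F_2$ such that
\begin{align}
\label{S1} q &= \Lambda s - c\,R\divv s - b\,\nabla\gamma + F_1 \, ,\\
\label{S2} p &= a\,\Lambda\gamma + b\,\divv s + F_2 \, .
\end{align}
We abbreviate $D := \|F_1\|+\|F_2\|$. Applying $R\,\cdot$ to \eqref{S1} and using \eqref{rules}, we get
\begin{align}\label{S3}
R\cdot q = a\,\divv s + b\,\Lambda\gamma + R\cdot F_1 \, .
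\end{align}
The slip can now be eliminated from \eqref{S2} and \eqref{S3}:
\begin{align}\label{S4}
a\,p - b\,R\cdot q = (a^2-b^2)\,\Lambda\gamma + F_3, \qquad F_3 := a\,F_2 - b\,R\cdot F_1, \qquad \|F_3\|\leq2D \, .
\end{align}
The following pointwise inequality will be used for both the gap and the slip.

\begin{lemma}\label{kato}
Let $w\in H^1(\R^2;\R^n)$, and let $\eta$ be a measurable field with $|\eta|\leq1$ and $\eta\cdot w = |w|$. Then $\Lambda|w|\leq\eta\cdot\Lambda w$ almost everywhere. In particular, a non-negative $w\in H^1(\R^2)$ satisfies $\Lambda w\leq0$ almost everywhere on $\{w=0\}$.
\end{lemma}

\begin{proof}
The Poisson semigroup $P_\epsilon = e^{-\epsilon\Lambda}$ has a positive kernel. Hence
\begin{align*}
\eta\cdot(w-P_\epsilon w) - (|w|-P_\epsilon|w|) = P_\epsilon|w| - \eta\cdot P_\epsilon w\geq0 \, .
\end{align*}
Both $w$ and $|w|$ belong to $H^1$, which is the domain of $\Lambda$. We may therefore divide by $\epsilon$ and pass to the limit in $L^2$. For the last claim, let $\eta$ be the characteristic function of $\{w>0\}$.
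\end{proof}

We begin with the gap. Nothing is required of the size or the direction of $q$.

\begin{lemma}\label{gaplemma}
Assume \eqref{S1}, \eqref{S2}, $\gamma\geq0$ and $p\geq0$. If $p$ and $q$ vanish almost everywhere on $\{\gamma>0\}$, then $(a^2-b^2)\,\|\nabla\gamma\|\leq2D$.
\end{lemma}

\begin{proof}
We multiply \eqref{S4} by $\Lambda\gamma$ and obtain
\begin{align*}
a\,\langle p,\Lambda\gamma\rangle + b\,\langle q,\nabla\gamma\rangle = (a^2-b^2)\,\|\nabla\gamma\|^2 + \langle F_3,\Lambda\gamma\rangle \, .
\end{align*}
The two integrals on the left extend over $\{\gamma=0\}$ only. Almost everywhere on this set, $\nabla\gamma = 0$ and $\Lambda\gamma\leq0$. Thus the left-hand side is not positive.
\end{proof}

We turn to the slip. Let $Z := \{s=0\}$ be the stick set, and define
\begin{align*}
v := |s|, \qquad \tau := s/|s| \ \text{ outside } Z, \qquad \tau := 0 \ \text{ on } Z \, .
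\end{align*}
Let $\tau^\perp$ be the rotation of $\tau$ by a right angle, and let $\omega$ be the vector with components $\omega_j := \tau^\perp\cdot\partial_js$. Where $s$ is smooth and non-zero, $|\omega| = |s|\,|\nabla\tau|$. Almost everywhere we have $\partial_jv = \tau\cdot\partial_js$, and $\nabla s = 0$ on $Z$. Expressing the norm and the trace of $\nabla s$ in the frame $(\tau,\tau^\perp)$, we get
\begin{align}\label{split}
|\nabla s|^2 = |\nabla v|^2+|\omega|^2, \qquad \divv s = \tau\cdot\nabla v + \tau^\perp\cdot\omega \, .
\end{align}
The next lemma shows that a force opposite to the slip, however large, does not enter the bound for $\omega$.

\begin{lemma}\label{turning}
Let $s\in H^1(\R^2;\R^2)$ satisfy $\Lambda s = -G\,\tau + k$, where $G\geq0$ and $k\in L^2(\R^2;\R^2)$. Then $\|\omega\|\leq\|k\|$.
\end{lemma}

\begin{proof}
Outside $Z$, the equation and Lemma \ref{kato} give
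\begin{align*}
\tau^\perp\cdot\Lambda s = \tau^\perp\cdot k, \qquad \Lambda v\leq\tau\cdot\Lambda s\leq\tau\cdot k \, .
\end{align*}
The two inequalities imply $|\tau\cdot\Lambda s|^2\leq|\Lambda v|^2+|\tau\cdot k|^2$. Consequently
\begin{align*}
|\Lambda s|^2\leq|\Lambda v|^2+|k|^2 \, .
\end{align*}
This is also true on $Z$, where $\Lambda s = k$. We integrate and use the first identity in \eqref{rules}, which gives $\|\nabla s\|^2\leq\|\nabla v\|^2+\|k\|^2$. The claim follows from \eqref{split}.
\end{proof}

We can now prove the central estimate of the paper.

\begin{prop}\label{core}
Let $0\leq\F_0\leq M$ be constants. Assume \eqref{S1}, \eqref{S2} and, almost everywhere,
\begin{align*}
\gamma\geq0, \quad p\geq0, \quad p\,\gamma = 0, \qquad |q|\leq\F_0\,p, \quad q\cdot s = -\F_0\,p\,|s| \, .
\end{align*}
Then $\|p\|\leq C_1\,D$, where $C_1$ depends only on $a$, $b$ and $M$.
\end{prop}

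\begin{proof}
In this proof, $C$ depends only on $a$, $b$ and $M$. Lemma \ref{gaplemma} applies and gives $\|\nabla\gamma\| = \|\Lambda\gamma\|\leq CD$. From now on the gap is treated as a datum.

Write $p = p_*+p_Z$, where $p_Z$ equals $p$ on $Z$ and vanishes elsewhere. Since $\divv s = 0$ almost everywhere on $Z$, equation \eqref{S2} shows that $\|p_Z\|\leq CD$. Outside $Z$, the friction law means that $q = -\F_0\,p\,\tau$. Hence $\|q+\F_0\,p_*\tau\|\leq M\|p_Z\|\leq CD$. The equations \eqref{S1}, \eqref{S2} and \eqref{S4} therefore take the form
\begin{alignat}{2}
\label{R1} \Lambda s &= -\F_0\,p_*\,\tau + k, &\qquad \|k\|&\leq|c|\,\|\divv s\|+CD \, ,\\
\label{R2} b\,\divv s &= p_*+k_1, &\qquad \|k_1\|&\leq CD \, ,\\
\label{R3} a\,p_* + b\,\F_0\,R\cdot(p_*\tau) &= k_2, &\qquad \|k_2\|&\leq CD \, .
\end{alignat}
It remains to bound $p_*$.

{\bf Case $|b|\,\F_0\leq a/2$:} Here \eqref{R3} gives at once $\frac a2\,\|p_*\|\leq CD$.

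{\bf Case $|b|\,\F_0>a/2$:} Note that $\F_0>\frac12$ by \eqref{range}. From \eqref{S3} we have $\|\divv s\|\leq C\,(\|p_*\|+D)$. Together with \eqref{R1} and \eqref{R2}, this implies
\begin{align}\label{aux}
\|\Lambda v\|\leq\|\Lambda s\|\leq C\,(\|p_*\|+D), \qquad |b|\,\|k\|\leq|c|\,\|p_*\|+CD \, .
\end{align}
We multiply \eqref{R3} by $-\Lambda v$. In view of \eqref{rules}, the derivative of $v$ along $\tau$ appears:
\begin{align}\label{test}
a\,\langle p_*,-\Lambda v\rangle + \F_0\,\langle p_*,\,b\,\tau\cdot\nabla v\rangle = -\langle k_2,\Lambda v\rangle \, .
\end{align}
Outside $Z$, Lemma \ref{kato} and \eqref{R1} give
\begin{align*}
-\Lambda v\geq-\tau\cdot\Lambda s\geq\F_0\,p_*-|k| \, ,
\end{align*}
while \eqref{split} and \eqref{R2} give
\begin{align*}
b\,\tau\cdot\nabla v = b\,\divv s - b\,\tau^\perp\cdot\omega\geq p_*-|k_1|-|b|\,|\omega| \, .
\end{align*}
Since $p_*\geq0$, both bounds can be inserted into \eqref{test}. By Lemma \ref{turning} applied to \eqref{R1}, we have $\|\omega\|\leq\|k\|$. Thus
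\begin{align*}
(a+1)\,\F_0\,\|p_*\|^2\leq\big(a+|b|\,\F_0\big)\,\|k\|\,\|p_*\| + CD\,(\|p_*\|+D) \, .
\end{align*}
In the present case $a+|b|\,\F_0\leq3\,|b|\,\F_0$. The second inequality in \eqref{aux} now yields
\begin{align*}
\big(a+1-3\,|c|\big)\,\F_0\,\|p_*\|^2\leq CD\,(\|p_*\|+D) \, .
\end{align*}
By \eqref{margin} and $\F_0>\frac12$, we conclude that $\|p_*\|\leq CD$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We use the notation of Section \ref{reduction}. Let $S'$ and $S''$ be the parts of $S$ where $|y|<\rho/2$ and $|y|<\rho$. Put $M := \sup_S\F$, $\F_0 := \vartheta\,\F(x^0)$ and $o_\rho := \sup_{S''}|\F-\F(x^0)|$.

By \eqref{threshold}, we can write $q = -G\,\eta$ with a measurable tangent field $\eta$ such that $|\eta|\leq1$ and $\eta\cdot s = |s|$. Define $q_0 := -\F_0\,\tilde p\,O\eta$. Since $\zeta\geq0$, the functions $\tilde s$, $\tilde\gamma$, $\tilde p$, $q_0$ satisfy the pointwise conditions of Proposition \ref{core}. Moreover,
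\begin{align*}
\|\tilde q-q_0\|\leq o_\rho\,\|\tilde p\|+\|h\|_{L^2(S'')}, \qquad \|\tilde q\|\leq M\,\|\tilde p\|+\|h\|_{L^2(S'')} \, .
\end{align*}
By Proposition \ref{planar}, the same four functions solve \eqref{S1}, \eqref{S2} with the sources $F_1+q_0-\tilde q$ and $F_2$. Hence
\begin{align*}
\|\tilde p\|\leq C_1\,\big(C_0\,\rho\,(1+M)+o_\rho\big)\,\|\tilde p\| + C_\rho\,\big(E+\|h\|_{L^2(S'')}\big) \, .
\end{align*}
As $\F$ is continuous, we can fix $\rho$, independently of $\vartheta$, so that the factor in front of $\|\tilde p\|$ is at most $\frac12$. The norm $\|\tilde p\|$ is finite by the definition of a balanced pair, and it can be absorbed. This bounds $\tilde p$ and $\tilde q$, that is, $T$. The first inequality in \eqref{onebodyest} then bounds the traces.
\end{proof}

\section{Prescribed thresholds}\label{tresca}

We next construct equilibria for a given threshold. The following closure property will be used repeatedly.

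\begin{lemma}\label{closure}
Let $(u^j,t^j)$ be equilibria with thresholds $G^j$. Suppose that $u^j\rightharpoonup u$ in $H^1(\Omega)$, and that $t^j\rightharpoonup t$ and $G^j\rightharpoonup G$ in $L^2(K)$ for every compact $K\subset S$. Then $(u,t)$ is an equilibrium with threshold $G$.
\end{lemma}

\begin{proof}
For $\phi\in V_0$, the jump $\jump{\phi}$ has compact support in $S$, so \eqref{weak} passes to the limit. The constraints $\gamma\geq0$, $p\geq0$ and $|q|\leq G$ are convex and closed. By compactness of the trace, $\gamma^j-\gamma$ and $s^j-s$ tend to zero strongly in $L^2(S)$. Hence the products $p^j\gamma^j$, $q^j\cdot s^j$ and $G^j|s^j|$ converge weakly in $L^1(K)$ to $p\,\gamma$, $q\cdot s$ and $G\,|s|$.
\end{proof}

For $0\leq G\in L^2(S)$, let $u_G$ be the unique minimiser over $\mathcal{K}$ of the strictly convex, coercive functional
\begin{align*}
J_G(w) := \tfrac12\,\E(w,w)-\ell(w)+\int_SG\,|s(w)|\,da \, .
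\end{align*}

\begin{prop}\label{given}
Assume (A1)--(A3).
\begin{enumerate}[(a)]
\item There is a constant $E_0$, independent of $G$, such that $\|u_G\|_{H^1(\Omega)}\leq E_0$.
\item There is $t_G = -p_G\,\nu+q_G$ such that $(u_G,t_G)$ is an equilibrium with threshold $G$. For every compact $K\subset S$ we have $\|t_G\|_{L^2(K)}\leq C_K\,(1+\|G\|_{L^2(S)})$.
\item If $G^j\rightharpoonup G$ in $L^2(S)$, then $t_{G^j}\rightharpoonup t_G$ in $L^2(K)$ for every compact $K\subset S$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) We have $u^0\in\mathcal{K}$ and $s(u^0) = 0$. Thus $J_0(u_G)\leq J_G(u_G)\leq J_0(u^0)$, and Korn's inequality gives the bound.

(b) For $\epsilon>0$, let $u^\epsilon$ minimise
\begin{align*}
J^\epsilon(w) := J_0(w)+\int_SG\,\Big(\sqrt{|s(w)|^2+\epsilon^2}-\epsilon\Big)\,da+\frac1{2\epsilon}\int_S\big(\gamma(w)_-\big)^2\,da
\end{align*}
over $u^0+V$. Here $\gamma_\pm = \max\{\pm\gamma,0\}$, and the last integral is finite because $\gamma(w)_-\leq|\jump{w-u^0}|$. Comparison with $u^0$ gives $\|u^\epsilon\|_{H^1(\Omega)}\leq E_0$ and $\|\gamma^\epsilon_-\|^2_{L^2(S)}\leq C\epsilon$. Every weak limit point $u$ as $\epsilon \to 0$ therefore belongs to $\mathcal{K}$. It satisfies $J_G(u)\leq\liminf J^\epsilon(u^\epsilon)\leq J_G(w)$ for all $w\in\mathcal{K}$. Hence $u^\epsilon\rightharpoonup u_G$.

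The Euler--Lagrange equation says that $u^\epsilon$ is balanced by the traction $t^\epsilon \in L^2(S;\R^3)$ with components
\begin{align*}
p^\epsilon = \frac{\gamma^\epsilon_-}{\epsilon}, \qquad q^\epsilon = -\frac{G\,s^\epsilon}{\sqrt{|s^\epsilon|^2+\epsilon^2}} \, .
\end{align*}
We apply Proposition \ref{planar} to this pair at an arbitrary point of $S$. In the notation \eqref{tilde}, we have $\tilde\gamma = \tilde\gamma_+-m\,\epsilon\,\tilde p$. In particular $\tilde p\in H^1(\R^2)$, and $\tilde p$ vanishes where $\tilde\gamma_+>0$. By Lemma \ref{kato},
\begin{align*}
\langle\tilde p,\Lambda\tilde\gamma\rangle = \langle\tilde p,\Lambda\tilde\gamma_+\rangle - m\,\epsilon\,\langle\tilde p,\Lambda\tilde p\rangle\leq0 \, .
\end{align*}
Multiplying \eqref{S4} by $\tilde p$, we therefore find
\begin{align*}
a\,\|\tilde p\|\leq|b|\,\|\tilde q\|+2\,C_0\,\rho\,(\|\tilde p\|+\|\tilde q\|)+C_\rho\,(1+E_0) \, .
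\end{align*}
We fix $\rho$ small and use $|q^\epsilon|\leq G$. After covering $K$ by finitely many neighbourhoods, we obtain $\|t^\epsilon\|_{L^2(K)}\leq C_K\,(1+\|G\|_{L^2(S)})$, uniformly in $\epsilon$. A subsequence of $t^\epsilon$ converges weakly in $L^2_{\rm loc}(S)$ to some $t_G$. Since
\begin{align*}
p^\epsilon\,\gamma^\epsilon = -\epsilon\,(p^\epsilon)^2, \qquad 0\leq q^\epsilon\cdot s^\epsilon+G\,|s^\epsilon|\leq\epsilon\,G \, ,
\end{align*}
the argument of Lemma \ref{closure} shows that $(u_G,t_G)$ is an equilibrium with threshold $G$.

(c) Put $u^j := u_{G^j}$. Adding the variational inequalities for the two minimisers, we get
\begin{align*}
\E(u^j-u_G,\,u^j-u_G)\leq\int_S(G^j-G)\,\big(|s(u_G)|-|s(u^j)|\big)\,da \, .
\end{align*}
By (a), the functions $|s(u^j)|$ lie in a compact subset of $L^2(S)$, so the right-hand side tends to zero. Thus $u^j\to u_G$ in $H^1(\Omega)$. The tractions are bounded in $L^2_{\rm loc}(S)$ by (b), and \eqref{weak} identifies each of their weak limit points with $t_G$.
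\end{proof}

\section{Increasing the friction}\label{continuation}

A solution of the contact problem is obtained from a fixed point of $G\mapsto\F\,p_G$. For large $\F$, we know neither that this map is compact nor that it leaves a ball invariant. We therefore raise the coefficient in steps of fixed size, and treat each increment as part of the term $h$ in Theorem \ref{main2}.

\begin{lemma}\label{fixed}
Let $K\subset S$ be compact, and let $X$ be the cone of non-negative functions in $L^2(K)$, with norm $\|\cdot\|_K$. Let $\Psi:X\to X$ be weakly sequentially continuous. Assume that there are $L_1,L_2>0$ such that
\begin{enumerate}[(a)]
\item $\|\Psi(G)\|_K\leq L_1\,(1+\|G\|_K)$ for all $G\in X$;
\item $\|G\|_K\leq L_2\,(1+\|h\|_K)$ whenever $G,h\in X$, $0\leq\vartheta\leq1$ and $G = \vartheta\,\Psi(G)+h$.
\end{enumerate}
Then $\Psi$ has a fixed point.
\end{lemma}

\begin{proof}
Choose an orthonormal basis $(\varphi_n)$ of $L^2(K)$, and put $|G|_*^2 := \sum_n2^{-n}\,(\int_KG\,\varphi_n\,da)^2$. This norm comes from a scalar product, and it induces the weak topology on bounded sets. The set $X_r := \{G\in X\,:\,\|G\|_K\leq r\}$ is convex and compact for $|\cdot|_*$. The nearest point projection $\pi_r:X\to X_r$ with respect to $|\cdot|_*$ is therefore well defined and non-expansive in this norm. In particular, $\pi_r$ is weakly sequentially continuous.

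Let $\mathcal{H}$ be the class of weakly sequentially continuous maps from $X$ to $X$ with bounded range. We call $\vartheta\in[0,1]$ \emph{solvable} if, for every $H\in\mathcal{H}$, the equation
\begin{align*}
G = \vartheta\,\Psi(G)+H(G)
\end{align*}
has a solution in $X$. The value $0$ is solvable, by Schauder's theorem in $(X_r,|\cdot|_*)$ with large $r$.

Suppose that $\vartheta$ is solvable, and let $0<\delta\leq1/(2L_1L_2)$ satisfy $\vartheta+\delta\leq1$. Take $H\in\mathcal{H}$ with $\|H(\cdot)\|_K\leq B$, and put $r := 1+2L_2\,(1+B)$. The map $H+\delta\,\Psi\circ\pi_r$ belongs to $\mathcal{H}$. Hence there is $G\in X$ with
\begin{align*}
G = \vartheta\,\Psi(G)+H(G)+\delta\,\Psi(\pi_rG) \, .
\end{align*}
By (b) and (a),
\begin{align*}
\|G\|_K\leq L_2\,\big(1+B+\delta\,L_1\,(1+r)\big)\leq L_2\,(1+B)+\tfrac12\,(1+r) = r \, .
\end{align*}
Thus $\pi_rG = G$, which shows that $\vartheta+\delta$ is solvable. After finitely many steps we reach $\vartheta = 1$, and we choose $H = 0$.
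\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose first that $\F$ has compact support $K\subset S$. We extend functions on $K$ by zero and define $\Psi(G) := \F\,p_G$. By Proposition \ref{given}, this map is weakly sequentially continuous and satisfies condition (a) of Lemma \ref{fixed}.

If $G = \vartheta\,\Psi(G)+h$, then $(u_G,t_G)$ is an equilibrium with threshold $\vartheta\,\F\,p_G+h$ on all of $S$, and $\|u_G\|_{H^1(\Omega)}\leq E_0$. We cover $K$ by finitely many of the neighbourhoods $S'$ from Theorem \ref{main2}. This gives $\|p_G\|_K\leq C\,(1+\|h\|_K)$, and condition (b) follows. Hence $\Psi$ has a fixed point $G$, and $(u_G,t_G)$ is a solution.

In the general case, we choose $\chi_j\in C_c(S)$ with $0\leq\chi_j\leq1$, such that $\chi_j = 1$ on any given compact subset of $S$ for all large $j$. The first part provides solutions $(u^j,t^j)$ for the coefficients $\chi_j\F$, with $\|u^j\|_{H^1(\Omega)}\leq E_0$. Let $x^0\in S$, and let $S'\subset S''$ be the neighbourhoods that Theorem \ref{main2} assigns to $x^0$ and to the coefficient $\F$. For large $j$, the threshold of $(u^j,t^j)$ equals $\F\,p^j$ on $S''$. Hence $t^j$ is bounded in $L^2(S')$.

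Along a diagonal subsequence, $u^j\rightharpoonup u$ in $H^1(\Omega)$ and $t^j\rightharpoonup t$ in $L^2_{\rm loc}(S)$. The thresholds $\chi_j\F\,p^j$ then converge weakly in $L^2_{\rm loc}(S)$ to $\F\,p$. By Lemma \ref{closure}, $(u,t)$ is a solution. Its traces belong to $H^1_{\rm loc}(S)$ by Lemma \ref{onebody}.
\end{proof}

\appendix

\section{Auxiliary results}

We first recall the classical solution of the Lam\'e system in a half-space.

\begin{lemma}\label{halfspace}
Let $\varphi = (z,w)$ be a Schwartz field on $\R^2$ whose Fourier transform vanishes near zero. The Lam\'e system with constants $\mu_i$, $\lambda_i$ has a solution $\Phi\in H^2(H_i;\R^3)$ with trace $\varphi$ and with traction $\N_i\varphi$ with respect to the outer normal. It satisfies
\begin{align}\label{extension}
\sup_{y_3}\|\Phi(\cdot,y_3)\|+\|\Lambda^{-1/2}\nabla\Phi\|_{L^2(H_i)}\leq C\,\|\varphi\| \, .
\end{align}
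\end{lemma}

\begin{proof}
We treat $i=1$ and drop the index. For $y_3<0$ we put
\begin{align*}
W := e^{y_3\Lambda}\varphi, \qquad Q := -\kappa^{-1}\,e^{y_3\Lambda}\big(\Lambda^{-1}\divv z+w\big), \qquad \Phi := W+y_3\,\nabla Q \, .
\end{align*}
The functions $W$ and $Q$ are harmonic, and $\kappa\,\partial_3Q = -\divv W$. Hence $\Delta\Phi = 2\,\nabla\partial_3Q$ and $\divv\Phi = (1-\kappa)\,\partial_3Q$. Since $(\lambda+\mu)(\kappa-1) = 2\mu$, it follows that $\mu\,\Delta\Phi+(\lambda+\mu)\,\nabla\divv\Phi = 0$. At $y_3 = 0$ we compute, for $j = 1,2$, and using $\lambda\,(\kappa-1) = \mu\,(3-\kappa)$,
\begin{align*}
\mu\,(\partial_3\Phi_j+\partial_j\Phi_3) &= \mu\,\big(\Lambda z_j-\kappa^{-1}R_j\divv z+(1-\kappa^{-1})\,\partial_jw\big) \, ,\\
\lambda\divv\Phi+2\mu\,\partial_3\Phi_3 &= \mu\,\big((1+\kappa^{-1})\,\Lambda w-(1-\kappa^{-1})\divv z\big) \, .
\end{align*}
These are the components of $\N_1\varphi$. The formula for $\Phi$ also shows that
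\begin{align*}
|\xi|\,|\hat\Phi|+|\widehat{\nabla\Phi}|\leq C\,|\xi|\,e^{y_3|\xi|/2}\,|\hat\varphi| \, ,
\end{align*}
which gives \eqref{extension}. The case $i = 2$ follows by reflection in the plane $y_3 = 0$. The reflection reverses the normal components, and so it changes the sign of $b$ in \eqref{Nab}.
\end{proof}

The second lemma shows that no force can be concentrated on the rim.

\begin{lemma}\label{rim}
There are $\chi_n\in C_c^\infty(\R^3)$ with $0\leq\chi_n\leq1$ and $\chi_n = 1$ near $\Sigma$, such that $\chi_n\to0$ almost everywhere on $S$, and $\chi_n\phi\to0$ in $H^1(\Omega)$ for every bounded $\phi\in V$. In particular, $V_0$ is dense in $V$.
\end{lemma}

\begin{proof}
A compact subset of $\R^3$ with finite one-dimensional Hausdorff measure has zero $2$-capacity, see \cite[Section 4.7]{EG}. Hence we can choose $\chi_n$ with values in $[0,1]$, equal to one near $\Sigma$,, and tending to zero in $H^1(\R^3)$. After passing to a subsequence, $\chi_n\to0$ almost everywhere in $\Omega$ and on $S$. For bounded $\phi$, the convergence of $\chi_n\phi$ follows from the product rule and dominated convergence. Bounded fields are dense in $V$, by truncation of the components.
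\end{proof}

\begin{proof}[Proof of Corollary \ref{QVI}]
Let $\phi\in V$ be bounded. We test \eqref{weak} with the field that equals $(1-\chi_n)\,|\phi_i|\,\nu$ on $\Omega_i$ and vanishes on the other body. Since $p\geq0$, Fatou's lemma and Lemma \ref{rim} give
\begin{align*}
\int_Sp\,|\phi_i|\,da\leq C\,\big(1+\|u\|_{H^1(\Omega)}\big)\,\|\phi\|_{H^1(\Omega)} \, .
\end{align*}
By truncation, this extends to all $\phi\in V$. As $|t|\leq(1+\sup\F)\,p$, both sides of \eqref{weak} are continuous on $V$. By density, \eqref{weak} holds for every $\phi\in V$. For $w\in\mathcal{K}$ we choose $\phi = w-u$ and observe that, by \eqref{P2} and \eqref{P3},
\begin{equation*}
t\cdot\jump{w-u} = p\,\gamma(w)+q\cdot\big(s(w)-s(u)\big)\geq-\F\,p\,\big(|s(w)|-|s(u)|\big) \, . \qedhere
\end{equation*}
\end{proof}

\end{document}
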